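\documentclass[11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}{Example}
\newtheorem*{notation}{Notation}
\newcommand{\cA}{\mathcal A}
\newcommand{\cU}{\mathcal U}
\newcommand{\one}{\mathbf 1}
\newcommand{\Id}{\operatorname{Id}}

\title{Square-Root Singularities of Green Functions\\ on Hyperbolic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The transition probabilities of a random walk on a group are the coefficients of its Green function. On a free group, this function is governed by a finite positive polynomial system, and singularity analysis applies. On general hyperbolic groups, the local limit theorems of Gou\"ezel and Lalley rest instead on a Tauberian argument, which requires a symmetric walk and gives only the leading term. We show that the Green function continues analytically beyond its radius of convergence, where it has a square-root branch point. This holds for every irreducible finite-range walk on a cocompact Fuchsian group. On any non-elementary hyperbolic group, it holds for an open set of such walks containing all the symmetric ones. This settles the local limit problem for nonsymmetric walks on surface groups and gives complete asymptotic expansions. It also shows that every Cayley graph of a non-elementary hyperbolic group has an interval of purely absolutely continuous spectrum.
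\end{abstract}

\begin{small}
\tableofcontents
\end{small}

\section{Introduction}

Pivoteau and Salvy~\cite{PS} describe a chain of steps leading from a positive system $Y=H(z,Y)$ to asymptotic expansions of the coefficients of its solution. Building on the Drmota--Lalley--Woods theorem~\cite{Drmota,Lalley93,Woods} and on work of Bell, Burris and Yeats~\cite{BBY}, they organize it around two principles. A nonnegative solution at a point certifies that this point is not beyond the radius of convergence. The dominant eigenvalue of the Jacobian matrix then decides the nature of the singularity. The aim of this article is to apply these principles to random walks on hyperbolic groups, where no finite system is available. We first state the problem and the results, and then outline the steps.

\paragraph{The Local Limit Problem}
Let $\mu$ be a finitely supported probability measure whose support generates a non-elementary hyperbolic group $\Gamma$ as a semigroup. Let $p_n=\mu^{*n}$, and let $R$ be the radius of convergence of the Green function $G_z(x)=\sum_np_n(x)z^n$. The problem is to prove that, up to periodicity,
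\begin{equation}\label{eq:llt}
p_n(x)\sim c_0(x)R^{-n}n^{-3/2}.
\end{equation}
On free groups this is due to Gerl and Woess~\cite{GW} for nearest-neighbor walks and to Lalley~\cite{Lalley93} in general. For \emph{symmetric} $\mu$, it was proved by Gou\"ezel and Lalley~\cite{GL} on cocompact Fuchsian groups and by Gou\"ezel~\cite{Gou14} on all non-elementary hyperbolic groups.

These last two works are the closest to this one. They estimate $\partial_rG_r$ as $r\to R$ along the real axis, and use self-adjointness to pass to the coefficients. For nonsymmetric walks on cocompact Fuchsian groups, the results of~\cite{Gou14} give only the averaged form $\sum_{k\le n}kR^kp_k(x)\sim C\sqrt n$. To our knowledge, two questions have remained open: whether~\eqref{eq:llt} holds for these walks, and whether, even for symmetric walks, $R$ is an algebraic branch point of $G_z$.

\paragraph{Results}
We answer both questions positively. The results hold for all measures that satisfy a strong Ancona inequality at $R$, which we call \emph{regular} (Definition~\ref{def:regular}). They include:
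\begin{enumerate}
\item every $\mu$ as above on a cocompact Fuchsian group;
\item every symmetric $\mu$ as above on a non-elementary hyperbolic group;
\item every measure supported in a given finite set and sufficiently close to a regular measure supported in that set.
\end{enumerate}
Regularity in the first two cases is a theorem of Gou\"ezel. The third case is Theorem~\ref{thm:open}. For regular $\mu$, we prove that $G_z(x)$ is a holomorphic function of $\sqrt{1-z/R}$, in a neighborhood of $0$ that does not depend on $x$ (Theorem~\ref{thm:sqrt}). It follows that, up to periodicity,
\[
p_n(x)\sim R^{-n}n^{-3/2}\Bigl(c_0(x)+\frac{c_1(x)}n+\frac{c_2(x)}{n^2}+\dotsb\Bigr),\qquad c_0(x)>0
\]
(Theorem~\ref{thm:expansion}). There is also a Gaussian estimate that is uniform in $x$ (Theorem~\ref{thm:uniform}). We do not prove that all nonsymmetric measures on all hyperbolic groups are regular.

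\paragraph{Absolutely Continuous Spectrum}
For symmetric $\mu$, going beyond $R$ means entering the spectrum of the Markov operator. Theorem~\ref{thm:spectrum} shows that this spectrum is purely absolutely continuous near its upper edge, with a density that vanishes like a square root. On free groups this follows from the algebraic description of $G_z$. For the standard Cayley graphs of surface groups and for regular hyperbolic tilings (see the survey~\cite{Keller}), we know of no earlier proof that any absolutely continuous spectrum exists.

\paragraph{A System in a Banach Algebra}
The first step is to look for $G_z$ in the form $G_Re^{u}$, where $u$ may grow linearly but has H\"older increments. An implicit function theorem in H\"older spaces was used by Gou\"ezel~\cite{Gou17} at $z=1$, inside the disk of convergence. At $z=R$, the sum that would invert the linearized equation diverges. In Section~\ref{sec:system}, a summation by parts replaces it by a bounded operator $B$. The substitution $u=Bf$ then produces an analytic system $f=H(z,f)$ whose Jacobian is a positive transfer operator. For other extensions of the Drmota--Lalley--Woods theorem to infinite systems, see~\cite{DGM}.

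\paragraph{Dominant Eigenvalue and Singular Behavior}
This Jacobian has a simple dominant eigenvalue $\Lambda\le1$. If $\Lambda$ were smaller than~$1$, there would be a positive solution beyond $R$, which is impossible (Section~\ref{sec:eigenvalue}). The resulting identity $\Lambda=1$ is the counterpart of the vanishing of the pressure in~\cite{GL,Gou14}, where transfer operators with the same weight are built on Cannon's automaton. A partition of unity replaces the automaton here, and makes the operator irreducible. The square root is then obtained from the left and right eigenvectors (Section~\ref{sec:singular}), and the consequences are drawn in Section~\ref{sec:asymptotic}.

\section{Green Function Systems and their Solutions}

This section recalls the facts on hyperbolic groups and Green functions that are needed, and introduces the function spaces in which the system will be solved.

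\subsection{Hyperbolic Groups}

\begin{notation}
Throughout, $\Gamma$ is a non-elementary hyperbolic group with identity $e$ and a finite symmetric generating set $\Sigma$. The word length is $|x|$ and $d(x,y)=|x^{-1}y|$. We write $x\sim x'$ when $x'\in x\Sigma$, and $[x,y]$ for a geodesic. The Gromov product is $(x|y)_w=\frac12(d(w,x)+d(w,y)-d(x,y))$, with $(x|y)=(x|y)_e$. For a function $u$ on $\Gamma$, we set $u(x,y)=u(x^{-1}y)$ and $\check u(x)=u(x^{-1})$. The letters $C,c$ denote positive constants that may change from line to line.
\end{notation}

Fix an integer $\delta\ge1$ with two properties. First, $(x|y)\ge\min((x|w),(w|y))-\delta$ for all $x,y,w$. Second, geodesics from $w$ to $x$ and to $y$ are within distance $\delta$ at equal times up to $(x|y)_w$. We use the following consequence of $\Gamma$ being non-elementary.

\begin{lemma}[{\cite[\S2]{Gou14}}]\label{lem:join}
There is an integer $M$ such that for all $x,y\in\Gamma$, some $g$ with $|g|\le M$ satisfies $|xgy|\ge|x|+|y|$.
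\end{lemma}

For such a $g$, the definition of the Gromov product gives
\begin{equation}\label{eq:join}
(x|xgy)\ge|x|-M/2.
\end{equation}

\subsection{Nonnegative Solutions}

A probability measure $\mu$ is \emph{admissible} when its support $S$ is finite and generates $\Gamma$ as a semigroup. The radius $R$ is then finite and independent of $x$. Since $\Gamma$ is nonamenable, $G:=G_R$ is finite~\cite[Thm.~7.8]{Woess}. For $|z|\le R$, the function $G_z$ solves the infinite system
\begin{equation}\label{eq:green}
Y(x)=\one_e(x)+z\sum_s\mu(s)Y(s^{-1}x),\qquad x\in\Gamma.
\end{equation}
Cutting paths at their first visit to $x$ gives
\begin{equation}\label{eq:super}
G_r(x)G_r(y)\le G_r(e)G_r(xy),\qquad 0<r\le R.
\end{equation}
In particular, multiplying $x$ on either side by a generator changes $G_r(x)$ by a bounded factor, uniformly for $r\in[R/2,R]$. This is \emph{Harnack's inequality}.

The system~\eqref{eq:green} has many solutions. The next proposition, an analogue of~\cite[\S3.3]{PS}, recognizes the Green function among them.

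\begin{proposition}\label{prop:nonneg}
Let $Y\ge0$ solve~\eqref{eq:green} at $z=r>0$. Then $r\le R$. If moreover $Y'$ solves~\eqref{eq:green} at $z=r'\in(0,r)$ and $0\le Y'\le Y$, then $Y'=G_{r'}$.
\end{proposition}
\begin{proof}
Iteration gives $Y=\sum_{m<n}r^mp_m+r^np_n*Y$. Thus $G_r\le Y$ is finite, and $r^np_n*Y\le Y$. The remainder in the same identity for $Y'$ is therefore at most $(r'/r)^nY$, which tends to~$0$ pointwise.
\end{proof}

Set $W(x)=G(x)G(x^{-1})$. The following bound is due to Gou\"ezel~\cite[\S2]{Gou14}. We recall his proof, which does not use symmetry.

\begin{lemma}\label{lem:sphere}
The sums $\sum_{|x|=k}W(x)$ are bounded independently of $k$.
\end{lemma}
\begin{proof}
For $r\in[R/2,R)$, let $w_k=\sum_{|x|=k}G_r(x)G_r(x^{-1})$. Then $\sum_kw_k=\sum_n(n+1)p_n(e)r^n$ is finite. On pairs with $|x|=k$ and $|y|=l$, the map $(x,y)\mapsto xgy$ of Lemma~\ref{lem:join} has fibers of bounded size: by~\eqref{eq:join}, $x$ is at bounded distance from the $k$th point of $[e,xgy]$. Hence~\eqref{eq:super} and Harnack's inequality give
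\[
w_kw_l\le C(w_{k+l}+\dots+w_{k+l+M})\le C_0w_{k+l},
\]
with $C_0$ independent of $r$. If $w_k>C_0$ for some $k\ge1$, then $w_{nk}\to\infty$, a contradiction. It remains to let $r\to R$.
\end{proof}

\subsection{Regular Measures}

\begin{definition}
Let $\beta>0$. For $f:\Gamma\to\mathbb C$, set $\nabla f(x)=e^{\beta|x|}\max_{x'\sim x}|f(x')-f(x)|$. The space $\cA_\beta$ consists of the $f$ with finite norm $\|f\|=\|f\|_\infty+\|\nabla f\|_\infty$. The space $\cU_\beta$ consists of the $u:\Gamma\to\mathbb C$ with finite norm
\[
\|u\|=\max_{|x|\le1}|u(x)|+\sup_{x\sim x',\,y\sim y'}e^{\beta d(x,y)}\bigl|u[x,x';y,y']\bigr|,
\]
where $u[x,x';y,y']=u(x',y')-u(x,y')-u(x',y)+u(x,y)$.
\end{definition}

The space $\cA_\beta$ is a Banach algebra, on which each left translation is bounded. The space $\cU_\beta$ is a Banach space, stable under $u\mapsto\check u$. Both grow as $\beta$ decreases. They are related by the increments $D_au(x)=u(a^{-1}x)-u(x)$, which satisfy
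\begin{equation}\label{eq:cocycle}
D_{ab}u(x)=D_bu(a^{-1}x)+D_au(x).
\end{equation}

\begin{lemma}\label{lem:spaces}
Let $f\in\cA_\beta$ and $u\in\cU_\beta$. Then
\begin{enumerate}
\item $|f(x)-f(y)|\le C\|\nabla f\|_\infty e^{-\beta(x|y)}$;
\item each $D_a$ is bounded from $\cU_\beta$ to $\cA_\beta$, and $|u(x)|\le C\|u\|(1+|x|)$;
\item $|u(x,y)-u(x,v)-u(v,y)|\le C\|u\|$ for $v\in[x,y]$.
\end{enumerate}
\end{lemma}
\begin{proof}
1. Let $x_k,y_k$ be the points of $[e,x]$ and $[e,y]$ at distance $k=\lfloor(x|y)\rfloor$ from $e$. Sum the variations of $f$ along $[x,x_k]$, $[x_k,y_k]$ and $[y_k,y]$. The middle segment has length at most $\delta$, and the other two give geometric series.

2. For $\sigma\in\Sigma$, we have $D_\sigma u(y')-D_\sigma u(y)=u[e,\sigma;y,y']$. This bounds $\nabla D_\sigma u$, and then $D_\sigma u$ by summation from $e$. Both claims follow from~\eqref{eq:cocycle}.

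3. The quantity $u[x,v;v,y]=u(x,v)+u(v,y)-u(x,y)-u(e)$ is the sum of the double differences over pairs formed by an edge of $[x,v]$ and an edge of $[v,y]$. Its modulus is thus at most $\|u\|\sum_{i,j\ge0}e^{-\beta(i+j)}$.
\end{proof}

\begin{definition}\label{def:regular}
An admissible measure is \emph{regular} when $\log G\in\cU_\alpha$ for some $\alpha>0$, that is, when
\[
\left|\log\frac{G(x,y)G(x',y')}{G(x',y)G(x,y')}\right|\le Ce^{-\alpha d(x,y)}\qquad\text{for all }x\sim x',\ y\sim y'.
\]
\end{definition}

This is the special case, for $r=R$ and two pairs of neighbors, of the \emph{strong uniform Ancona inequalities} of~\cite{Gou14}. These extend Ancona's work~\cite{Ancona} up to the radius of convergence, and are the main external input of this article.

\begin{theorem}[{Gou\"ezel \cite[\S2 and Appendix~A]{Gou14}}]\label{thm:gouezel}
An admissible measure on $\Gamma$ is regular if it is symmetric, or if $\Gamma$ is a cocompact Fuchsian group.
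\end{theorem}

\begin{example}\label{ex:free}
The simple random walk on the free group of rank~2 serves as a running example, since it can be checked by hand. Here $G_z(x)=F^{|x|}/(1-zF)$ with $F=z(1+3F^2)/4$. Thus $R=2/\sqrt3$, $G(x)=3^{1-|x|/2}$ and $W(x)=3^{2-|x|}$. The double differences of $\log G$ vanish for distinct edges.
\end{example}

\section{A System in a Banach Algebra}\label{sec:system}

From now on $\mu$ is regular, with exponent $\alpha$. We fix $\beta\in(0,\alpha)$ with $e^{\beta\delta}\le2$, and write $\cA=\cA_\beta$ and $\cU=\cU_\beta$. This section constructs a system in $\cA$ whose solutions give solutions of~\eqref{eq:green}.

\subsection{Descent and Transfer Operator}

On a free group, a word is shortened by deleting its first letter. The following lemma provides a H\"older substitute. Fix an integer $N>M+2\delta$ and let $E=\{a\in\Gamma:|a|\le N+M\}$.

\begin{lemma}\label{lem:descent}
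There are nonnegative functions $\pi_a\in\cA$, for $a\in E$, such that
\begin{enumerate}
\item $\pi_a(x)=0$ unless $|x|-|a^{-1}x|\ge1$;
\item $\pi_a(x)\ge1/\#E$ when $|x|-|a^{-1}x|\ge N-M$;
\item $\kappa:=1-\sum_a\pi_a$ is nonnegative, $\kappa(e)=1$, and $\kappa(x)=0$ for $|x|\ge N$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\varrho_0(x,y)=e^{-\beta(x|y)}$ for $x\ne y$ and $\varrho_0(x,x)=0$. Then $\varrho_0(x,y)\le2\max(\varrho_0(x,w),\varrho_0(w,y))$. By Frink's lemma~\cite{Frink}, there is a metric $\varrho$ with $\varrho_0/4\le\varrho\le\varrho_0$. Bounded $\varrho$-Lipschitz functions belong to $\cA$.

Let $X_a^+$ and $X_a^-$ be the sets where $|x|-|a^{-1}x|=2(a|x)-|a|$ is at least $N-M$ and at most~$0$, respectively. For $x\in X_a^+$ and $y\in X_a^-$, we have $(a|x)>(a|y)+\delta$, and hence $(x|y)\le(a|y)+\delta\le|a|+\delta$. The two sets are therefore at positive $\varrho$-distance. For large $C$, the function $\theta_a=\min(1,C\varrho(\cdot,X_a^-))$ is $1$ on $X_a^+$ and $0$ on $X_a^-$.

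Take $\pi_a=\theta_a/\max(1,\sum_b\theta_b)$. The first two properties are clear. For the third, $e$ lies in every $X_a^-$, while any $x$ with $|x|\ge N$ lies in $X_a^+$ for the point $a$ of $[e,x]$ with $|a|=N$.
\end{proof}

The \emph{descent operator} $\Pi$ and the \emph{transfer operator} $T$ are
\[
\Pi f(x)=\sum_{a\in E}\pi_a(x)f(a^{-1}x),\qquad
Tf(x)=\sum_{a\in E}t_a(x)f(ax),\quad t_a(x)=\pi_a(ax)\frac{W(ax)}{W(x)}.
\]
Since $\log W\in\cU_\alpha$, the ratio $W(ax)/W(x)$ is in $\cA$ and is bounded away from~$0$. Thus $T$ is a positive bounded operator on $\cA$. With $\langle f,k\rangle=\sum_xW(x)f(x)k(x)$, a change of variable gives
\begin{equation}\label{eq:adjoint}
\langle Tf,k\rangle=\langle f,\Pi k\rangle\qquad\text{for finitely supported }k.
\end{equation}

\begin{example}
In Example~\ref{ex:free}, deletion of the first letter would give $Tf(x)=\frac13\sum f(\sigma x)$, where $\sigma$ runs over the generators with $|\sigma x|>|x|$. The function equal to $4/3$ at $e$ and to $1$ elsewhere is a positive eigenvector for the eigenvalue~$1$.
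\end{example}

\subsection{Summation by Parts}

Linearizing~\eqref{eq:green} at $G$ leads to the operator $\Id-P$, where
\[
Pu(x)=\sum_{s\in S}P_s(x)u(s^{-1}x),\qquad P_s(x)=R\mu(s)\frac{G(s^{-1}x)}{G(x)}.
\]
The functions $P_s$ are in $\cA$, are bounded away from $0$, and have sum $1-\one_e/G(e)$. Set
\[
k_x(y)=\frac{G(xy^{-1})}{G(x)G(y^{-1})}.
\]
Since $G$ solves~\eqref{eq:green} at $z=R$,
\begin{equation}\label{eq:fundamental}
k_x-\sum_sP_s(x)k_{s^{-1}x}=\one_x/W(x).
\end{equation}
A formal inverse of $\Id-P$ therefore sends $f$ to the function $x\mapsto\langle f,k_x\rangle$. This sum need not converge. However, $k_x(y)$ hardly changes when a long word $y$ is shortened from the left. This suggests the definition
\begin{equation}\label{eq:B}
Bf(x)=\langle f,k_x-\Pi k_x\rangle
=\sum_yW(y)f(y)\Bigl(\kappa(y)k_x(y)+\sum_{a}\pi_a(y)\bigl(k_x(y)-k_x(a^{-1}y)\bigr)\Bigr).
\end{equation}

\begin{proposition}\label{prop:B}
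For $f\in\cA$, the double sum in~\eqref{eq:B} converges absolutely. The operator $B$ is bounded from $\cA$ to $\cU$, and
\[
(\Id-P)B=\Id-T.
\]
\end{proposition}

\noindent The proof is postponed to Appendix~\ref{app:B}.

\subsection{The System and its Jacobian}

It is convenient to let the measure vary too. Fix a finite set $S'\supset S$. For $\mu'\in\mathbb C^{S'}$, $z\in\mathbb C$ and $f\in\cA$, define
\begin{equation}\label{eq:H}
H(\mu',z,f)=f-1+\frac{\one_e}{G(e)}e^{-Bf(e)}+z\sum_{s\in S'}\mu'(s)\exp\bigl(D_s(\log G+Bf)\bigr).
\end{equation}
Here $G$ and $B$ remain those of $\mu$.

\begin{proposition}\label{prop:system}
The map $H$ is holomorphic with values in $\cA$, and is real for real arguments. The equation $f=H(\mu',z,f)$ holds if and only if $Y=Ge^{Bf}$ solves~\eqref{eq:green} with $\mu'$ in place of $\mu$. At the point $(\mu,R,0)$,
\[
H=0,\qquad\frac{\partial H}{\partial f}=T,\qquad\frac{\partial H}{\partial z}=\frac1R\Bigl(1-\frac{\one_e}{G(e)}\Bigr).
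\]
\end{proposition}
\begin{proof}
The operators $D_sB$ are bounded on the Banach algebra $\cA$, which gives holomorphy. The equivalence is obtained by dividing~\eqref{eq:green} by $Y(x)$. With $u=Bf$, the term of~\eqref{eq:H} that is linear in $f$ at $(\mu,R,0)$ is
\[
f-\frac{\one_e}{G(e)}u+\sum_sP_sD_su=f-(\Id-P)u=Tf.
\]
The other two values follow from $\sum_sP_s=1-\one_e/G(e)$.
\end{proof}

In contrast with the systems of~\cite{PS}, the Taylor coefficients of $H$ need not be nonnegative. The positivity of $T$ and that of $Ge^{Bf}$ for real $f$ will be sufficient.

\section{Dominant Eigenvalue}\label{sec:eigenvalue}

The role of the Perron--Frobenius theorem is played by the following statement, proved in Appendix~\ref{app:PF}.

\begin{proposition}\label{prop:PF}
There exist $\Lambda>0$, a real function $h\in\cA$ with $\inf h>0$, and a positive continuous linear form $\nu$ on $\cA$, such that
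\[
Th=\Lambda h,\qquad\nu\circ T=\Lambda\nu,\qquad\nu(h)=1.
\]
Moreover,
\begin{enumerate}
\item the restriction of $T$ to $\ker\nu$ has spectral radius smaller than $\Lambda$;
\item $\nu$ vanishes on finitely supported functions;
\item if $f\in\cA$ is nonnegative, then $f(x)=O(e^{-\beta|x|})$ or $\inf T^kf>0$ for some $k\ge1$.
\end{enumerate}
\end{proposition}

\subsection{Value at the Radius of Convergence}

\begin{theorem}\label{thm:Lambda}
The dominant eigenvalue is $\Lambda=1$.
\end{theorem}
\begin{proof}
By~\eqref{eq:adjoint}, $W(e)\,T^n1(e)=\langle1,\Pi^n\one_e\rangle$. The function $\Pi^n\one_e$ takes values in $[0,1]$ and is supported in the ball of radius $n(N+M)$. Lemma~\ref{lem:sphere} thus gives $T^n1(e)=O(n)$. As $\Lambda^{-n}T^n1(e)\to\nu(1)h(e)>0$, it follows that $\Lambda\le1$.

If $\Lambda<1$, then $\Id-T$ is invertible. The implicit function theorem provides a real solution of $f=H(\mu,r,f)$ for some $r>R$. Then $Ge^{Bf}$ is a positive solution of~\eqref{eq:green} at $r$, in contradiction with Proposition~\ref{prop:nonneg}.
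\end{proof}

\subsection{Growth of the Eigenvector}

Two further properties are needed. One makes the singularity nondegenerate, and the other identifies the branch that carries the Green function. Set
\[
\phi=Bh\in\cU,\qquad V=\sum_{s\in S}P_s\,(D_s\phi)^2\in\cA.
\]

\begin{proposition}\label{prop:phi}
We have $\nu(V)>0$, and $c(1+|x|)\le\phi(x)\le C(1+|x|)$ for all $x$.
\end{proposition}
\begin{proof}
The upper bound is in Lemma~\ref{lem:spaces}. Proposition~\ref{prop:B} and Theorem~\ref{thm:Lambda} give $P\phi=\phi$.

\smallskip\noindent\emph{Positivity.}
The operator $\widetilde Tf=T(hf)/h$ is a Markov operator, with transition probabilities $\tilde t_a(y)=t_a(y)h(ay)/h(y)$ from $y$ to $ay$. Consider the finitely supported nonnegative measures $m_n=Wh\,\Pi^n\kappa$. By~\eqref{eq:adjoint}, $m_{n+1}(k)=m_n(\widetilde Tk)$ for every function $k$, so that
\[
m_{n+1}(k_x)-m_n(k_x)=\sum_{y,a}m_n(y)\tilde t_a(y)\bigl(k_x(ay)-k_x(y)\bigr).
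\]
Since $\kappa=1-\Pi1$ and $\Pi^n1(y)=0$ for $n>|y|$, we have $\sum_nm_n=Wh$. Also $(Wh\tilde t_a)(y)=(Wh\pi_a)(ay)$. Summing over $n$ and adding $m_0(k_x)$ therefore produces the absolutely convergent sum~\eqref{eq:B} for $f=h$. Thus
\[
\phi(x)=\lim_nm_n(k_x)\ge0.
\]
As $k_e$ is the constant $1/G(e)$, we get $\phi(e)=m_0(1)/G(e)>0$. Then $\phi=P^n\phi$ and admissibility imply $\phi>0$ everywhere.

\smallskip\noindent\emph{Nondegeneracy.}
We have $P^n1(x)=\sum_{m\ge n}R^mp_m(x)/G(x)\to0$. Since $\phi=P^n\phi$ is nonzero, it is unbounded. Suppose that $V(x)=O(e^{-\beta|x|})$. Then $D_s\phi(x)=O(e^{-\beta|x|/2})$ for $s\in S$, and also for $s\in\Sigma$ by~\eqref{eq:cocycle} and admissibility. Deleting the letters of a geodesic word one by one from the left shows that $\phi$ is bounded, a contradiction. By Proposition~\ref{prop:PF}, $\inf T^kV>0$ for some $k$. Hence $\nu(V)=\nu(T^kV)>0$.

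\smallskip\noindent\emph{Linear growth.}
Suppose that $L=\liminf_{|x|\to\infty}\phi(x)$ is finite, and take $|x_n|\to\infty$ with $\phi(x_n)\to L$. For $x_n\ne e$, we have $\sum_sP_s(x_n)D_s\phi(x_n)=0$, and each term has a nonnegative lower limit. Hence $\phi(s^{-1}x_n)\to L$ for all $s\in S$. By induction, $\phi(ax_n)\to L$ for every $a\in\Gamma$. Then $V(ax_n)\to0$ for every $a$, and $T^kV(x_n)\to0$, which was just excluded.

Thus $\phi$ tends to infinity. Let $C_1$ be the bound in Lemma~\ref{lem:spaces}(3) for $\phi$, and choose $n_0\ge1$ with $\phi(x)\ge C_1+1$ for $|x|\ge n_0$. Cutting $[e,x]$ into pieces of length at least $n_0$ gives $\phi(x)\ge\lfloor|x|/n_0\rfloor$. Together with $\phi>0$, this is the lower bound.
\end{proof}

\section{Singular Behavior}\label{sec:singular}

We first treat the singularity at $R$, together with its dependence on the measure, and then the rest of the circle of convergence.

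\subsection{Real Positive Dominant Singularity}

Define
\[
\psi=\sqrt{\frac{2\nu(1)}{\nu(V)}}\;\phi.
\]
This has the same shape as the constant for finite systems in~\cite[\S8.1]{PS}, with $\nu$ and $h$ as left and right eigenvectors.

\begin{theorem}\label{thm:sqrt}
Let $\mu$ be regular. There is a holomorphic map $\tau\mapsto u_\tau=-\tau\psi+O(\tau^2)$ from a disk around $0$ to $\cU$, real for real $\tau$, such that
\[
G_z(x)=G(x)\exp\bigl(u_{\sqrt{1-z/R}}(x)\bigr)
\]
for all $x\in\Gamma$ and all $z$ in a fixed neighborhood of $R$ with $|z|<R$.
\end{theorem}

\begin{theorem}\label{thm:open}
Among the probability measures supported in a finite set $S'$, the regular ones form an open set, on which the radius of convergence is real-analytic.
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:sqrt} and~\ref{thm:open}]
The first part is the usual reduction at a simple eigenvalue, as in~\cite{CR}.

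\smallskip\noindent\emph{A curve of solutions.}
Write $f=-th+f_0$ with $t\in\mathbb C$ and $f_0\in\ker\nu$. At $(\mu,R,0)$, the derivative of $H-f$ with respect to $(z,f_0)$ is
\[
(\zeta,f_0)\longmapsto\zeta\,\frac{\partial H}{\partial z}+(T-\Id)f_0.
\]
It is an isomorphism from $\mathbb C\times\ker\nu$ to $\cA$, since $T-\Id$ is invertible on $\ker\nu$ and $\nu(\partial H/\partial z)=\nu(1)/R>0$. The implicit function theorem solves $f=H(\mu',z,f)$ by holomorphic functions $z=Z(\mu',t)$ and $f_0=f_0(\mu',t)$ near $(\mu,0)$. By uniqueness, they are real for real arguments.

Since $Th=h$, one differentiation gives $\partial_tZ=0$ and $\partial_tf_0=0$ at $(\mu,0)$. A second one gives
\[
\partial_t^2Z\;\frac{\partial H}{\partial z}+(T-\Id)\,\partial_t^2f_0+\frac{\phi(e)^2}{G(e)}\one_e+V=0.
\]
Applying $\nu$ yields
\begin{equation}\label{eq:fold}
\partial_t^2Z(\mu,0)=-R\,\nu(V)/\nu(1)<0.
\end{equation}

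Set $U(\mu',t)=B(-th+f_0(\mu',t))$. The map $\partial_tU$ is continuous with values in $\cU$, and equals $-\phi$ at $(\mu,0)$. Lemma~\ref{lem:spaces}(2) and the lower bound of Proposition~\ref{prop:phi} show that, for real $(\mu',t)$ near $(\mu,0)$,
\begin{equation}\label{eq:monotone}
\partial_tU(\mu',t)(x)\le-\phi(x)/2\qquad\text{for all }x\in\Gamma.
\end{equation}

\smallskip\noindent\emph{Identification with the Green function.}
Let $\mu'$ be a probability measure on $S'$ close to $\mu$. Its support contains $S$, so it is admissible. By~\eqref{eq:fold}, $Z(\mu',\cdot)$ has a nondegenerate local maximum $R'$ at a real point $t_*$ near $0$. Both $R'$ and $t_*$ are analytic in $\mu'$. There is a local holomorphic change of variable $t=t(\tau)$, real on the real axis, with
\[
t(0)=t_*,\qquad t'(0)>0,\qquad Z(\mu',t(\tau))=R'(1-\tau^2).
\]
By Proposition~\ref{prop:system}, $Y_\tau=G\exp U(\mu',t(\tau))$ solves the system~\eqref{eq:green} of $\mu'$ at $z=R'(1-\tau^2)$. For small $\tau>0$, \eqref{eq:monotone} gives $0<Y_\tau\le Y_0$. Proposition~\ref{prop:nonneg} then shows that $R'$ is at most the radius of convergence for $\mu'$, and that $Y_\tau$ is the Green function of $\mu'$ at $R'(1-\tau^2)$.

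By~\eqref{eq:monotone}, $\partial_\tau Y_\tau(e)\ne0$ at $\tau=0$. The derivative of this Green function with respect to $z$ is thus unbounded as $z\to R'$, so $R'$ is its radius of convergence. By monotone convergence, its value at $R'$ is $Y_0$. Since $\log Y_0\in\cU$, the measure $\mu'$ is regular. This proves Theorem~\ref{thm:open}.

For $\mu'=\mu$, we have $t_*=0$, $R'=R$, and $t'(0)^2=2\nu(1)/\nu(V)$ by~\eqref{eq:fold}. With $u_\tau=U(\mu,t(\tau))$, the identity of Theorem~\ref{thm:sqrt} holds for real $z<R$ near $R$. It extends to complex $z$ by analytic continuation.
\end{proof}

\subsection{Other Dominant Singularities}

Let $q=\gcd\{m\ge1:p_m(e)>0\}$ be the period. For each $x$, there is a residue $n_x$ modulo $q$ outside which $p_n(x)=0$. Thus
\begin{equation}\label{eq:period}
G_{\omega z}(x)=\omega^{n_x}G_z(x)\qquad\text{when }\omega^q=1.
\end{equation}
Cartwright~\cite{Cartwright} proved that the points $\omega R$ are the only singularities on the circle of convergence. We give the argument in a form that is uniform in $x$.

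\begin{proposition}\label{prop:domain}
Let $\mu$ be regular. For small enough $\varepsilon>0$, all the functions $z\mapsto G_z(x)$ extend analytically to the disk $|z|\le R(1+\varepsilon^2)$ slit along the rays $\omega[R,\infty)$, $\omega^q=1$. There they satisfy $|G_z(x)|\le G(x)e^{C(1+|x|)}$.
\end{proposition}
\begin{proof}
Near the points $\omega R$, this follows from Theorem~\ref{thm:sqrt} and~\eqref{eq:period}. Let $z_0$ be any other point with $|z_0|=R$. There is $m\ge1$ with $b:=p_m(e)>0$ and $z_0^m\ne R^m$. Write $p_m=b\one_e+\lambda$ with $\lambda\ge0$. Since $G(e)$ is finite, $bR^m<1$. For $|z|\le R$, the binomial formula gives
\[
A_z:=\sum_{n\ge0}z^{mn}p_{mn}=\frac1{1-bz^m}\sum_{k\ge0}\Bigl(\frac{z^m}{1-bz^m}\Bigr)^{k}\lambda^{*k}.
\]
As $|1-bz_0^m|>1-bR^m$, the right-hand side converges in a disk around $z_0$ independent of $x$. There $|A_z|\le CA_R\le CG$. Now $G_z=\sum_{j<m}z^jp_j*A_z$ and $R^jp_j*G\le G$. Hence $G_z$ extends to this disk with $|G_z|\le CG$. Compactness of the circle concludes the proof.
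\end{proof}

\section{Asymptotic Behavior and Spectrum}\label{sec:asymptotic}

The local expansion and the domain of analyticity are now known. They determine the asymptotic behavior of the coefficients and, in the symmetric case, the edge of the spectrum.

\subsection{Local Limit Theorems}

\begin{theorem}\label{thm:expansion}
Let $\mu$ be regular. In particular, $\mu$ may be any admissible measure on a cocompact Fuchsian group, or any symmetric admissible measure on a non-elementary hyperbolic group. For each $x$, there are real numbers $c_j(x)$ such that for every $J\ge1$, as $n\to\infty$ with $n\equiv n_x\pmod q$,
\[
p_n(x)=R^{-n}n^{-3/2}\Bigl(\sum_{j<J}\frac{c_j(x)}{n^j}+O(n^{-J})\Bigr),\qquad c_0(x)=\frac{q\,G(x)\psi(x)}{2\sqrt\pi}>0.
\]
\end{theorem}
\begin{proof}
By Theorem~\ref{thm:sqrt}, $G_z(x)$ is a convergent power series in $(1-z/R)^{1/2}$ whose linear coefficient is $-G(x)\psi(x)$. Proposition~\ref{prop:domain} allows the term-by-term transfer of~\cite[Thm.~VI.5]{FS}. Integer powers of $1-z/R$ contribute nothing. For odd $j$, the $n$th coefficient of $(1-z/R)^{j/2}$ is $R^{-n}n^{-j/2-1}/\Gamma(-j/2)$ times an asymptotic series in $1/n$ with constant term~$1$, where $\Gamma(\cdot)$ is Euler's function. By~\eqref{eq:period}, the $q$ singularities contribute equally when $n\equiv n_x$.
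\end{proof}

\begin{example}
In Example~\ref{ex:free}, expanding $F$ at $R$ gives $\psi(x)=\sqrt2\,(2+|x|)$. With $q=2$, one recovers the classical constant $c_0(e)=6\sqrt{2/\pi}$.
\end{example}

Because Theorem~\ref{thm:sqrt} is an expansion in $\cU$, the point $x$ may also move with $n$. The next result gives an equivalent of $p_n(x)$ throughout the range $|x|=O(\sqrt n)$. For uniform estimates on trees, see~\cite{Lalley91}.

\begin{theorem}\label{thm:uniform}
Let $\mu$ be regular. There is $\eta>0$ such that, as $n\to\infty$, uniformly over the $x$ with $|x|\le\eta n$ and $n_x\equiv n\pmod q$,
\[
p_n(x)=c_0(x)\,R^{-n}n^{-3/2}\Bigl(e^{-\psi(x)^2/(4n)}+O\Bigl(\frac{1+|x|}n\Bigr)\Bigr).
\]
\end{theorem}
\begin{proof}
Write $\psi$ for $\psi(x)$, which is comparable to $1+|x|$. Apply Cauchy's formula on the boundary of the domain of Proposition~\ref{prop:domain}, with $\varepsilon\le1$. On the upper side of the positive slit, $z=R(1+s^2)$ corresponds to $\tau=-is$. For small $\eta$, the outer circle is negligible and
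\[
\frac{R^np_n(x)}{G(x)}=\frac{2q}\pi\int_0^\varepsilon\frac{s\,\operatorname{Im}e^{u_{-is}(x)}}{(1+s^2)^{n+1}}\,ds+O(e^{-cn}).
\]
The Taylor coefficients of $u_\tau$ are real. Hence $u_{-is}(x)$ has real part $O(s^2\psi)$ and imaginary part $s\psi+O(s^3\psi)$. This gives the first of the bounds
\[
\bigl|\operatorname{Im}e^{u_{-is}(x)}-\sin(s\psi)\bigr|\le Cs^3\psi^2e^{Cs^2\psi},\qquad
\bigl|(1+s^2)^{-n-1}-e^{-ns^2}\bigr|\le(s^2+ns^4)e^{-ns^2/2}.
\]
The second is elementary, as is $(1+s^2)^{-n-1}\le e^{-ns^2/2}$. For small $\eta$ and large $n$, we have $C\psi\le n/4$. Up to an error $O(\psi^2n^{-5/2})$, the integral is therefore
\[
\int_0^\infty se^{-ns^2}\sin(s\psi)\,ds=\frac{\sqrt\pi\,\psi}{4n^{3/2}}\,e^{-\psi^2/(4n)}.\qedhere
\]
\end{proof}

\subsection{Edge of the Spectrum}

When $\mu$ is symmetric, its Markov operator on $\ell^2(\Gamma)$ is self-adjoint with norm $\rho=1/R$. Its spectral measure $\mathsf m$ is defined by $\int\lambda^n\,d\mathsf m(\lambda)=p_n(e)$.

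\begin{theorem}\label{thm:spectrum}
Let $\mu$ be a symmetric admissible measure on a non-elementary hyperbolic group. There is $\varepsilon>0$ such that $I=(\rho-\varepsilon,\rho]$ is contained in the spectrum of the Markov operator, and the spectrum is purely absolutely continuous on $I$. On this interval,
\[
d\mathsf m(\lambda)=\frac1\pi\,b(\lambda)\sqrt{\rho-\lambda}\;d\lambda,
\]
where $b$ is analytic in a neighborhood of $I$ and positive on $I$.
\end{theorem}
\begin{proof}
By Theorems~\ref{thm:gouezel} and~\ref{thm:sqrt}, separating even and odd powers of $\tau$ gives, for real $\lambda>\rho$ near $\rho$,
\[
\int\frac{d\mathsf m(t)}{\lambda-t}=\frac1\lambda G_{1/\lambda}(e)=a(\lambda)-b(\lambda)\sqrt{\lambda-\rho}.
\]
Here $a,b$ are holomorphic near $\rho$ and real on the real axis, and $b(\rho)>0$. Both sides are holomorphic in a disk around $\rho$ slit along $(-\infty,\rho]$, so they agree there. The right-hand side extends continuously to the real axis from above. Stieltjes inversion gives the stated density, with no singular part. Finally, by translation invariance, every vector $\one_x$ has spectral measure $\mathsf m$, and these vectors span a dense subspace.
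\end{proof}

\begin{example}
Let $X$ be the graph of a regular tiling of the hyperbolic plane by compact polygons. Its group $\Gamma$ of orientation-preserving symmetries is a cocompact Fuchsian group. It is transitive on vertices, and the stabilizer of a vertex $o$ has finite order $k$. Let $\mu$ be uniform on the $g$ such that $go$ is adjacent to $o$. This measure is symmetric and admissible. For $n\ge1$, the return probability of the simple random walk on $X$ is $kp_n(e)$. The spectral measure of $X$ thus equals $k\mathsf m$ away from~$0$. Hence every such tiling has an interval of purely absolutely continuous spectrum, whether or not it is a Cayley graph.
\end{example}

\section{Conclusion}

For regular measures, the Green function of a hyperbolic group behaves at its radius of convergence like the solution of a finite irreducible nonlinear positive system. Two questions are left open.

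\paragraph{Regularity without symmetry}
The proofs use only one inequality at the single point $z=R$, and Theorem~\ref{thm:open} shows that it is stable under perturbation. We do not know whether it holds for every admissible measure on every hyperbolic group. In that generality, the local limit theorem and its refinements are reduced here to this inequality, but remain unproved.

\paragraph{Interior of the spectrum}
The continuation is local, and the length of the interval in Theorem~\ref{thm:spectrum} is not estimated. Farther from the edge, the positivity of the Jacobian is lost. The method does not decide whether the whole spectrum of a surface group is absolutely continuous.

\appendix

\section{Proof of Proposition~\ref{prop:B}: Summation by Parts}\label{app:B}

Assume that $\|f\|\le1$. Let $\chi_a=\exp(D_a\log\check G)$, so that $\chi_a$ and $1/\chi_a$ belong to $\cA_\alpha$ and $\chi_a(w,x)=G(x,wa)/G(x,w)$. Evaluate~\eqref{eq:B} at $x^{-1}y$ and write the summation variable as $w^{-1}y$. This gives
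\[
Bf(x,y)=\sum_wK_w(x,y)F_w(x,y),
\]
where
\[
K_w(x,y)=\frac{G(x,w)G(w,y)}{G(x,y)},\qquad
F_w(x,y)=f(w,y)\Bigl(\kappa(w,y)+\sum_a\pi_a(w,y)\Bigl(1-\frac{\chi_a(w,x)}{\chi_a(w,y)}\Bigr)\Bigr).
\]
The estimates are expressed with the numbers
\[
i=(y|w)_x,\qquad j=(x|w)_y,\qquad l=(x|y)_w,
\]
which lie in $\frac12\mathbb N$ and satisfy $d(x,y)=i+j$, $d(x,w)=i+l$ and $d(y,w)=j+l$.

\paragraph{Mass of the kernel}
Let $v$ be the point of a fixed geodesic $[x,y]$ at distance $\lfloor i\rfloor$ from $x$. It is within $\delta+1$ of both $[x,w]$ and $[w,y]$, and $|d(v,w)-l|\le\delta+1$. Lemma~\ref{lem:spaces}(3) for $\log G$ and Harnack's inequality give
\begin{gather*}
G(x,w)\le CG(x,v)G(v,w),\qquad G(w,y)\le CG(w,v)G(v,y),\\
G(x,y)\ge cG(x,v)G(v,y).
\end{gather*}
Hence $K_w(x,y)\le CW(v,w)$. By Lemma~\ref{lem:sphere}, uniformly in $x,y,i,l$,
\begin{equation}\label{eq:mass}
\sum_{w\text{ with given }(i,l)}K_w(x,y)\le C.
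\end{equation}

\paragraph{Convergence}
By Lemma~\ref{lem:spaces}(1), $|1-\chi_a(w,x)/\chi_a(w,y)|\le Ce^{-\alpha l}$. The same bound holds for $\kappa(w,y)$, which vanishes when $l\ge N$. Thus each term of $F_w$ is $O(e^{-\alpha l})$. Since $0\le i\le d(x,y)$, the bound~\eqref{eq:mass} proves absolute convergence and
\begin{equation}\label{eq:size}
|Bf(x,y)|\le C(1+d(x,y)).
\end{equation}

\paragraph{Double differences}
Fix $x'\sim x$ and $y'\sim y$. Let $\Delta_1$ and $\Delta_2$ be the differences obtained by replacing $x$ by $x'$ and $y$ by $y'$. We have
\[
F_w(x,y)=f(w,y)-\sum_a\chi_a(w,x)\,(f\pi_a/\chi_a)(w,y),
\]
with $\chi_a\in\cA_\alpha$ and $f\pi_a/\chi_a$ bounded in $\cA_\beta$. Therefore
\[
|\Delta_1F_w|\le Ce^{-\alpha(i+l)},\qquad|\Delta_2F_w|\le Ce^{-\beta(j+l)},\qquad|\Delta_1\Delta_2F_w|\le Ce^{-\alpha(i+l)-\beta(j+l)}.
\]

If $x'=x\sigma$, then $\Delta_1\log K_w=(D_\sigma\log G)(x^{-1}w)-(D_\sigma\log G)(x^{-1}y)$. This is $O(e^{-\alpha i})$ by Lemma~\ref{lem:spaces}(1). The same argument with $\check G$ gives $\Delta_2\log K_w=O(e^{-\alpha j})$. Moreover,
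\[
\Delta_1\Delta_2\log K_w=-(\log G)[x,x';y,y']=O(e^{-\alpha(i+j)}).
\]
With the identity $e^{a+b+c}-e^a-e^b+1=(e^a-1)(e^b-1)+e^{a+b}(e^c-1)$, these give
\[
|\Delta_1K_w|\le CK_we^{-\alpha i},\qquad|\Delta_2K_w|\le CK_we^{-\alpha j},\qquad|\Delta_1\Delta_2K_w|\le CK_we^{-\alpha(i+j)}.
\]

By the product rule, $\Delta_1\Delta_2(K_wF_w)$ is the sum of
\[
(\Delta_1\Delta_2K_w)F_w,\qquad(\Delta_1K_w)(\Delta_2F_w),\qquad(\Delta_2K_w)(\Delta_1F_w),\qquad K_w(\Delta_1\Delta_2F_w),
\]
with factors evaluated at points of $\{x,x'\}\times\{y,y'\}$. Moving between these points changes $i,j,l$ by at most~$2$, and $K_w$ by a bounded factor. Since $\beta<\alpha$, each of the four products is at most
\[
CK_we^{-\alpha i-\beta j-\beta l}=Ce^{-\beta d(x,y)}\,K_w\,e^{-(\alpha-\beta)i-\beta l}.
\]
Summing with~\eqref{eq:mass} gives $|(Bf)[x,x';y,y']|\le Ce^{-\beta d(x,y)}$. Together with~\eqref{eq:size}, this shows that $B$ is bounded from $\cA$ to $\cU$.

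\paragraph{The identity}
By linearity, \eqref{eq:fundamental} and~\eqref{eq:adjoint},
\[
(\Id-P)Bf(x)=\frac{\langle f,(\Id-\Pi)\one_x\rangle}{W(x)}=f(x)-Tf(x).
\]
This concludes the proof.\qed

\section{Proof of Proposition~\ref{prop:PF}: Perron--Frobenius Property}\label{app:PF}

The argument is of the classical Ruelle--Perron--Frobenius type. Details are given because the weights $t_a$ may vanish. By Lemma~\ref{lem:descent}(1), $t_a(y)>0$ implies $|ay|\ge|y|+1$. In particular, $T^nf$ involves only values of $f$ at points of length at least~$n$.

\paragraph{Irreducibility}
Let $k\ge1$ and $|x|=kN$, and write $x=a_k\cdots a_1$ with all $|a_j|=N$. Given $y$, choose $g$ by Lemma~\ref{lem:join}, and consider the sequence
\[
y,\quad a_1gy,\quad a_2a_1gy,\quad\dots,\quad xgy.
\]
The length increases by at most $N+M$ at the first step and by at most $N$ at each other step. The total increase is at least $kN$, so each increase is at least $N-M$. By Lemma~\ref{lem:descent}(2), there is $\gamma>0$, independent of $k,x,y$, such that the coefficient of $f(xgy)$ in $T^kf(y)$ is at least $\gamma^k$. Moreover, by~\eqref{eq:join} and Lemma~\ref{lem:spaces}(1),
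\begin{equation}\label{eq:near}
|f(xgy)-f(x)|\le C_2\|f\|e^{-\beta kN}.
\end{equation}

Let $f\ge0$. If $f(x)>C_2\|f\|e^{-\beta kN}$ for one such $k$ and $x$, then $\inf T^kf>0$. Otherwise, compare any point $x$ with the last point of $[e,x]$ whose length is a multiple of $N$. This gives $f(x)=O(e^{-\beta|x|})$, which proves Part~3.

\paragraph{Quasi-compactness}
Let $\Lambda_n=\|T^n1\|_\infty$, the norm of $T^n$ on bounded functions, and let $\Lambda=\lim\Lambda_n^{1/n}\ge\gamma$. For $x'\sim x$,
\[
Tf(x')-Tf(x)=\sum_at_a(x)\bigl(f(ax')-f(ax)\bigr)+\sum_a\bigl(t_a(x')-t_a(x)\bigr)f(ax').
\]
Hence $\nabla(Tf)\le e^{-\beta}T(\nabla f)+C\|f\|_\infty$ pointwise. By iteration,
\[
\|\nabla T^nf\|_\infty\le e^{-\beta n}\Lambda_n\|\nabla f\|_\infty+C\|f\|_\infty\sum_{j<n}e^{-\beta j}\Lambda_j\Lambda_{n-1-j}.
\]
Thus the spectral radius of $T$ on $\cA$ is $\Lambda$.

Hennion's theorem~\cite{Hennion} states that if the unit ball of a Banach space is totally bounded for a second norm $|\cdot|$, and $\|T^nf\|\le r_n\|f\|+C_n|f|$, then the essential spectral radius of $T$ is at most $\liminf r_n^{1/n}$. The unit ball of $\cA$ is totally bounded for $\|\cdot\|_\infty$, since its elements are determined up to $O(e^{-\beta k})$ by their values on the ball of radius $k$. Consequently, the spectrum of $T$ in $|\lambda|>e^{-\beta}\Lambda$ consists of isolated eigenvalues of finite multiplicity, which are poles of the resolvent.

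\paragraph{A positive eigenvector}
For real $\lambda>\Lambda$, the resolvent $\sum_n\lambda^{-n-1}T^n$ is a positive operator. If $\Lambda$ were not in the spectrum, $v=\sum_n\Lambda^{-n}T^n1\ge1$ would be bounded, by monotone convergence. Then $Tv=\Lambda(v-1)\le\Lambda(1-1/\|v\|_\infty)v$, contrary to the definition of $\Lambda$.

So $\Lambda$ is a pole. The leading Laurent coefficient $Q$ of the resolvent there is nonzero and satisfies $|Qf|\le\|f\|_\infty Q1$. Thus $h=Q1$ is nonnegative and nonzero, and $Th=\Lambda h$. If $h(x)=O(e^{-\beta|x|})$, then $\Lambda^nh=T^nh\le Ce^{-\beta n}\Lambda_n$ for all $n$, which forces $h=0$. Part~3 therefore gives $\inf h>0$.

\paragraph{Simplicity and spectral gap}
The operator $\widetilde Tf=T(hf)/(\Lambda h)$ on $\cA$ is a Markov operator. Its powers are bounded for $\|\cdot\|_\infty$, so it has no nontrivial Jordan block on the unit circle. Let $\widetilde Tf=\omega f$ with $|\omega|=1$ and $\|f\|_\infty=1$, and fix $k$.

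The variance of $f$ under the probability measure $\widetilde T^k(y,\cdot)$ is at most $1-|f(y)|^2$. It can be made arbitrarily small by the choice of $y$. This measure gives mass at least $c(\gamma/\Lambda)^k$ to each of the points $xgy$ constructed above, where $|x|=kN$. By~\eqref{eq:near}, the oscillation of $f$ on the sphere of radius $kN$ is thus at most $2C_2\|f\|e^{-\beta kN}$. With Lemma~\ref{lem:spaces}(1), it follows that $f$ has a limit $f_\infty$ at infinity. Then $\omega^nf(y)=\widetilde T^nf(y)\to f_\infty$ for every $y$. Hence $\omega=1$ and $f$ is constant.

Thus $\Lambda$ is a simple eigenvalue of $T$, and the rest of the spectrum lies in a smaller disk. Its spectral projection has the form $f\mapsto\nu(f)h=\lim_n\Lambda^{-n}T^nf$, which gives Part~1. This limit shows that $\nu$ is positive and vanishes on finitely supported functions, which completes the proof.\qed

\end{document}
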